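\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\sO}{\mathcal O}
\newcommand{\sE}{\mathcal E}
\newcommand{\sH}{\mathcal H}
\newcommand{\sK}{\mathcal K}
\newcommand{\sL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\bar\partial}
\newcommand{\ord}{\operatorname{ord}}

\title[Uniformisation with polynomial growth]{Uniformisation with polynomial growth:\\ almost abelian K\"ahler groups and relative property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32Q30, 32J27, 32U35, 22D55}
\keywords{universal cover, Albanese map, extremal function, property (T)}

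\begin{document}

\begin{abstract}
We classify, in every dimension, the compact K\"ahler manifolds whose universal cover satisfies the Bernstein--Walsh inequality. They are the manifolds which, up to finite \'etale cover, have abelian fundamental group and surjective Albanese map. Many of them are of general type. The main step is a criterion, in terms of holomorphic functions of quadratic growth, for the Albanese kernel of a K\"ahler group to have relative property (T).
\end{abstract}

\maketitle

\section{Introduction}

Our starting point is a uniformisation problem of Iitaka.

\begin{conjecture}\label{iitaka}
A compact K\"ahler manifold with universal cover $\C^n$ has a finite \'etale cover which is a torus.
\end{conjecture}

Nakayama \cite{Nak99} settled the case of projective threefolds. H\"oring, Peternell and Radloff \cite{HPR11} treated large classes of fourfolds, and reduced the projective case to non-vanishing. The conjecture now follows from the recent preprint \cite{OAI26}, which proves Campana's prediction \cite{Cam04} that special manifolds have almost abelian fundamental group.

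In these works the hypothesis on the universal cover $\tilde X$ enters through the theorem of Kobayashi and Ochiai \cite{KO75}, which excludes fibrations of general type. One would like to read off the abelianity of $\pi_1(X)$ from the function theory of $\tilde X$, and for this purpose that argument is not available. Indeed, let $X$ be a double cover of an abelian variety of dimension $n\ge2$, branched along a smooth ample divisor. Then $X$ is of general type. Yet $\pi_1(X)$ is abelian, and $\tilde X$ is a double cover of $\C^n$ with the same potential theory at infinity as $\C^n$.

We give a function-theoretic characterisation which covers such manifolds as well. Let $r$ be the distance from a point $o\in\tilde X$ for a metric lifted from $X$, and set
\begin{align*}
\sO_d(\tilde X)&=\{f\in\sO(\tilde X)\ |\ f=O((1+r)^d)\},\\
\sL(\tilde X)&=\{u \text{ plurisubharmonic}\ |\ u\le\log(1+r)+O(1)\}.
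\end{align*}
These sets depend neither on the metric nor on $o$. Let $B$ be a small coordinate ball centred at $o$. We say that $\tilde X$ satisfies the \emph{Bernstein--Walsh inequality} if the extremal function
$$
\sup\{u\ |\ u\in\sL(\tilde X),\ u|_B\le0\}
$$
is locally bounded. For the unit ball of euclidean space this function is $\log^+|z|$.

\begin{theorem}\label{main}
For a compact K\"ahler manifold $X$ the following are equivalent.
\begin{enumerate}
\item $\tilde X$ satisfies the Bernstein--Walsh inequality.
\item There are a connected complex manifold $Y$ and surjective holomorphic maps $\varphi:Y\to\C^m$ and $\psi:Y\to\tilde X$ such that $\varphi$ is proper and $r\circ\psi=O((1+|\varphi|)^k)$ for some $k\geq 0$.
\item $\pi_1(X)$ is amenable, and there is a constant $C$ such that $\ord_o f\le Cd$ for all $d\ge1$ and all non-zero $f\in\sO_d(\tilde X)$.
\item Some finite \'etale cover of $X$ has free abelian fundamental group and surjective Albanese map.
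\end{enumerate}
\end{theorem}

There is no hypothesis on the Kodaira dimension or the algebraic dimension, and in (1) and (2) there is none on the group. The proof uses neither the minimal model program nor \cite{OAI26}.

\begin{corollary}\label{corlarge}
Suppose that $\tilde X$ satisfies the Bernstein--Walsh inequality. If $\pi_1(X)$ is generically large (resp.\ large), then a finite \'etale cover of $X$ admits a generically finite (resp.\ finite) map onto a torus which is an isomorphism on fundamental groups.
\end{corollary}

The difficulty in Theorem \ref{main} is the kernel of the map $\pi_1(X)\to\pi_1(\mathrm{Alb}(X))$. A priori it could be an infinite group, say of intermediate growth, which no linear representation detects. We deal with it by the following result, in which the group is arbitrary. Recall that a pair of groups $N\subset G$ has \emph{relative property} (T) if every unitary representation of $G$ with almost invariant vectors has a non-zero $N$-invariant vector \cite{BHV08}.

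\begin{theorem}\label{relT}
Let $X$ be a compact K\"ahler manifold with surjective Albanese map, and let $z:\tilde X\to\C^q$ be a lift of this map. Let $N$ be the kernel of $\pi_1(X)\to\pi_1(\mathrm{Alb}(X))$. Suppose that
\begin{equation}\tag{P}
\text{every $f\in\sO_2(\tilde X)$ is a polynomial in $z_1,\dots,z_q$.}
\end{equation}
Then the pair $N\subset\pi_1(X)$ has relative property {\rm(T)}.
\end{theorem}

This can be read as an existence theorem for holomorphic functions.

\begin{corollary}\label{corhaag}
Suppose that the Albanese map of $X$ is surjective, and that $\pi_1(X)$ is amenable or, more generally, has the Haagerup property. Then either $N$ is finite, or $\tilde X$ carries a holomorphic function of at most quadratic growth which is not a polynomial in $z$.
\end{corollary}

For $q=0$, Theorem \ref{relT} is due to Mok \cite{Mok95} and Korevaar--Schoen \cite{KS97}. If $\pi_1(X)$ does not have property (T), they rescale almost flat sections of a Hilbert bundle and obtain a holomorphic $1$-form with unitary coefficients. For $q>0$ this limit may well be one of the forms $dz_j$, and then it says nothing about $N$. In \cite{OAI26} forms with Hilbert coefficients are constructed on quotients of the Albanese fibres, and they are used to produce a fibration of general type. In our situation such a fibration would not be a contradiction. The implication $(3)\Rightarrow(4)$ is also a holomorphic relative of the converse to Kleiner's theorem \cite{Kle10} studied by Meyerovitch and Yadin \cite{MY16}.

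Let us describe the method. We twist a flat Hilbert bundle by the weight $e^{-\eps|z|^2}$, in the spirit of Gromov's small twists \cite{Gro91}. Given a twisted $1$-form, we subtract its best approximation by a form $\sum w_j\,dz_j$ and rescale only the \emph{error}. In the limit $\eps\to0$ the coefficients $w_j$ grow linearly, so we obtain holomorphic functions of quadratic growth. Hypothesis (P) then forces the error to be small (Section \ref{secdiv}). A computation with cup products turns this into a vanishing theorem (Section \ref{secvan}). Together the two facts allow us to differentiate twisted holomorphic sections with respect to $z$ as often as we like, and to conclude that they are entire functions of $z$.

One natural case remains open. We do not know whether (4) already holds when all bounded plurisubharmonic functions on $\tilde X$ are constant; see \cite{LZ96} for Liouville properties of coverings. In particular we cannot remove the growth condition from (2), so Theorem \ref{main} does not by itself give a second proof of Conjecture \ref{iitaka}.

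\begin{center}{\bf Notation}\end{center}

Throughout, $(X,\omega)$ is a connected compact K\"ahler manifold of dimension $n\geq 1$, and $G=\pi_1(X)$. The group $G$ is large if the fundamental group of the normalisation of each positive-dimensional subvariety has infinite image in $G$. It is generically large if this holds for the subvarieties through a very general point. We abbreviate plurisubharmonic to psh.

We fix an $L^2$-orthonormal basis $\eta_1,\dots,\eta_q$ of $H^0(X,\Omega^1_X)$ and primitives $z_j$ on $\tilde X$. Thus $z(gx)=z(x)+a_g$ for $g\in G$. The homomorphism $g\mapsto a_g$ has kernel $N$, and its image is a lattice $\Gamma\subset\C^q$. We put
$$
\Theta=\sum_j\eta_j\wedge\bar\eta_j,
$$
so that $\Theta$ lifts to $\partial\db|z|^2$. If the Albanese map is surjective, the $\eta_j$ are pointwise independent on a dense open set. Since $X$ is K\"ahler, the map $H^*(\mathrm{Alb}(X),\C)\to H^*(X,\C)$ is then injective.

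The $L^2$ norm is denoted by $\|\cdot\|$, and $C$ is a constant which may change from line to line.

\section{A reduction step}

In this section we reduce Theorem \ref{main} to the implication $(3)\Rightarrow(4)$. The first lemma is a pluripotential counterpart of a result on positive harmonic functions \cite{Pol19}. The envelopes in its proof are of the kind used for the Hele-Shaw flow \cite{RW15}.

\begin{lemma}\label{growth}
If every bounded psh function on $\tilde X$ is constant, then $G$ has subexponential growth. In particular it is amenable.
\end{lemma}

\begin{proof}
We may suppose that the translates of $B$ are disjoint. For $t>1$ let $V_t$ be the supremum of the $\omega$-psh functions $u\le0$ on $\tilde X$ such that $u\le-t$ on $B$. As $B$ is open, the upper regularisation of $V_t$ belongs to this family, so $V_t$ is $\omega$-psh. Clearly $-t\le V_t\le0$.

Choose a smooth exhaustion $\varrho\geq 0$ of $\tilde X$ with $d\varrho$ and $dd^c\varrho$ bounded, and a cut-off function $\chi\geq 0$ on $\R$ equal to $1$ near $0$. For $R\gg0$ the function $-t\chi(\varrho/R)$ belongs to the family. Hence $V_t$ has compact support. By balayage \cite{BT82}, the measure $(\omega+dd^cV_t)^n$ vanishes on the open set $\{V_t<0\}\setminus\bar B$.

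Set $\Omega_t=\{V_t<-1\}$ and $V'_t=\max(V_t,-1)$. By Stokes' formula the difference of the Monge--Amp\`ere measures of $V_t$ and $V_t'$ has total mass zero. It vanishes on $\{V_t>-1\}$ by \cite{BT87}. Therefore
\begin{equation}\label{volume}
\int_{\Omega_t}\omega^n\le\int_{\{V_t\le-1\}}(\omega+dd^cV'_t)^n
=\int_{\{V_t\le-1\}}(\omega+dd^cV_t)^n\le Ct^n,
\end{equation}
the last step being the Chern--Levine--Nirenberg inequality on $\bar B$.

Any $L^1_{\rm loc}$ cluster value of $V_t/t$, as $t\to\infty$, is a bounded psh function equal to $-1$ on $B$. So it is the constant $-1$, and Hartogs' lemma shows that $V_t/t\to-1$ locally uniformly. Let $S$ be a finite symmetric generating set of $G$ containing $1$, and let $a>1$. There is $t_0>1$ such that $V_{at}\le-t$ on $sB$ for all $s\in S$ and $t\ge t_0$. Then $V_{at}\circ s\le V_t$, whence $s\Omega_t\subset\Omega_{at}$. It follows that $S^kB\subset\Omega_{a^kt_0}$, and \eqref{volume} gives $|S^k|\le Ct_0^na^{kn}$. Since $a>1$ is arbitrary, the lemma follows.
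\end{proof}

\begin{lemma}\label{BW}
Let $\varphi:Y\to\C^m$ be a proper surjective holomorphic map from a connected manifold. Let $U\Subset Y$ be open and non-empty, and let $k\ge0$. There is a constant $C$ such that every psh function $u$ with $u\le k\log(1+|\varphi|)+O(1)$ satisfies
$$
u\le\sup_Uu+k\log^+|\varphi|+C.
$$
If $k=0$, then $u$ is constant.
\end{lemma}

\begin{proof}
The critical values of $\varphi$ form a nowhere dense analytic set. Outside this set, $\hat u(\zeta)=\max_{\varphi^{-1}(\zeta)}u$ is locally the maximum of finitely many psh functions, because $u$ is constant on the components of the fibres. So $\hat u$ extends to a psh function on $\C^m$ with $\hat u\le k\log(1+|\zeta|)+O(1)$.

Normalise $u$ so that the supremum of $\hat u$ on the unit ball is $0$. The three circles theorem gives $\hat u\le k\log^+|\zeta|$, hence $u\le k\log^+|\varphi|$ on $Y$. Moreover the maximum of $u$ on the compact set $\{|\varphi|\le1\}$ is $0$. If $k=0$, the maximum principle shows that $u$ is constant. In general the normalised functions form a relatively compact subset of $L^1_{\rm loc}(Y)$, so $\sup_Uu\ge-C$.
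\end{proof}

\begin{proposition}\label{easy}
In Theorem \ref{main}, condition $(4)$ implies $(1)$ and $(2)$, and each of these implies $(3)$.
\end{proposition}

\begin{proof}
Under (4) the Albanese map of the finite cover lifts to a proper surjective quasi-isometry $z:\tilde X\to\C^q$. This gives (2) with $Y=\tilde X$, and (1) by Lemma \ref{BW}.

Assume (1). If $u$ were a non-constant bounded psh function, the maximum principle would give a point $x$ with $u(x)>\sup_Bu$. The positive multiples of $u-\sup_Bu$ would then contradict (1). So $G$ is amenable by Lemma \ref{growth}. If $0\ne f\in\sO_d(\tilde X)$, then $\frac1d\log|f|\in\sL(\tilde X)$. Hence $\sup_{2B}|f|\le e^{Cd}\sup_B|f|$, and the Schwarz lemma bounds $\ord_of$ by $Cd/\log 2$.

Assume (2). Lemma \ref{BW} shows that bounded psh functions on $\tilde X$ are constant, so $G$ is amenable. Applied to $\frac1d\log|f\circ\psi|$, the same lemma gives a doubling inequality as above at a point $y\in\psi^{-1}(o)$. Thus $\ord_of\le\ord_y(f\circ\psi)\le Cd$.
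\end{proof}

\section{Almost flat Hilbert bundles}\label{secdiv}

In this section and the next we suppose that the Albanese map of $X$ is surjective and that (P) holds.

\subsection{Passing to the limit}

Let $\eps\in\R$. An \emph{$\eps$-bundle} is a hermitian holomorphic bundle of Hilbert spaces on $X$ which is locally isomorphic to a trivial one with its metric multiplied by $e^{-\eps\phi}$, where $\phi$ is real and $\partial\db\phi=\Theta$. Its Chern connection $D=D'+\db$ is locally $d-\eps\,\partial\phi$, so $D^2=\eps\Theta$. The conjugate of an $\eps$-bundle, identified with its dual, is a $(-\eps)$-bundle. A $0$-bundle is a unitary flat bundle.

In the local trivialisations, all the differential operators below act separately on the components in an orthonormal basis. Hence the K\"ahler identities hold, and so does the Bochner--Kodaira formula \cite[Ch.~VII]{Dem12}
\begin{equation}\label{BK}
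\Box''=\Box'+\eps\,[i\Theta,\Lambda].
\end{equation}
On sections it reads
\begin{equation}\label{BK0}
D^*D=2\,\db^*\db+\eps\tau,\qquad\tau=\Lambda(i\Theta).
\end{equation}
For the same reason, the elliptic estimates and the Sobolev embeddings hold with constants independent of the bundle, provided $|\eps|\le1$.

Consider now a sequence of $\eps_\nu$-bundles with $\eps_\nu\to0$. The index $\nu$ will usually be omitted. For a sequence of forms $s$ and of numbers $\mu>0$, we write $s=O(\mu)$ (resp.\ $s=o(\mu)$) if $s/\mu$ is bounded (resp.\ tends to zero) in \emph{every} $C^k$ norm.

Fix a non-principal ultrafilter, and denote limits along it by $\lim$. Choose a finite good cover of $X$ and potentials $\phi_a$ of $\Theta$, and write $\phi_a-\phi_b=2\,\mathrm{Re}\,h_{ab}$ with $h_{ab}$ holomorphic. The transition functions of an $\eps$-bundle have the form $e^{\eps h_{ab}}T_{ab}$, with $T_{ab}$ constant and unitary. The ultraproducts of the Hilbert spaces and of the $T_{ab}$ therefore define a unitary flat bundle $\sH$ on $X$. A sequence $s=O(1)$ has a pointwise limit $\lim s$ with values in $\sH$. By Taylor's formula this limit is smooth, and $\lim Ds=d\lim s$; the same holds for $\db$ and the adjoint operators. By equicontinuity, integrals of inner products also pass to the limit.

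We record what (P) says about such limits. Let $f$ be a holomorphic map from $\tilde X$ to a Hilbert space, with $|f|=O((1+r)^d)$ and $d\in\{1,2\}$. Each scalar component of $f$ is a polynomial in $z$. Its degree is at most $d$, since every $a\in\Gamma$ equals $a_g$ for some $g$ with $r(go)\le C|a|$. The coefficients of such a polynomial are fixed linear combinations of finitely many of its values. So $f$ is itself a polynomial of degree at most $d$ in $z$, with vector coefficients.

\begin{lemma}\label{hodge}
Let $W$ be a smooth closed $1$-form with values in a unitary flat bundle $\sH$. There are flat sections $a_l,b_l$ of $\sH$ such that
$$
W-\sum_l(a_l\eta_l+b_l\bar\eta_l)
$$
is an $L^2$ limit of exact forms.
\end{lemma}

\begin{proof}
Subtract from $W$ its orthogonal projection to the closure of the exact forms. What remains is harmonic, so its $(1,0)$-part is closed and holomorphic. A primitive of this part on $\tilde X$ has linear growth, hence is affine in $z$. Thus the $(1,0)$-part is $\sum a_l\eta_l$ with constant vectors $a_l$. These are $G$-invariant because the $\eta_l$ are independent. For the $(0,1)$-part, apply the same argument to the conjugate bundle.
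\end{proof}

\subsection{A division argument}

For a $q$-tuple $w=(w_j)$ of sections of an $\eps$-bundle, write $w\cdot\eta=\sum w_j\eta_j$. On a suitable open set we have $|w|\le C|w\cdot\eta|$. So the Poincar\'e inequality for the function $|w|$ gives $\|w\|\le C(\|w\cdot\eta\|+\|Dw\|)$. By \eqref{BK0},
\begin{equation}\label{Dw}
\|Dw\|^2\le2\|\db w\|^2+C|\eps|\,\|w\|^2.
\end{equation}
For small $|\eps|$, the expression $\|w\cdot\eta\|^2+\|\db w\|^2$ is therefore uniformly equivalent to the square of the Sobolev $H^1$ norm of $w$.

Let $\beta$ be a smooth $(1,0)$-form with values in the bundle, and define $Q(\beta)\geq 0$ by
$$
Q(\beta)^2=\min_w\left(\|\beta-w\cdot\eta\|^2+\|\db w\|^2\right).
$$
By the preceding remark there is a unique minimiser. From now on $w$ denotes this minimiser, and $\beta'=\beta-w\cdot\eta$. We have $Q(\beta)\le\|\beta\|$ and $\|w\|\le C\|\beta\|$. The Euler--Lagrange equation is
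\begin{equation}\label{EL}
\db^*\db w_j=\eta_j^*\beta',
\end{equation}
where $\eta_j^*$ is the adjoint of multiplication by $\eta_j$. In particular $w$ is smooth.

\begin{lemma}\label{bounds}
Consider a sequence of $\eps$-bundles with $\eps\to0$, smooth $(1,0)$-forms $\beta$ with $\|\beta\|=1$, and numbers $0<\mu\le1$. Suppose that
$$
Q(\beta)+\sqrt{|\eps|}\le C\mu\qquad\text{and}\qquad\db\beta=O(\mu).
$$
Then $w=O(1)$, $\beta'=O(\mu)$ and $Dw=O(\mu)$.
\end{lemma}

\begin{proof}
The bounds hold in $L^2$ by \eqref{Dw}. By \eqref{BK0} and \eqref{EL},
\begin{gather*}
\db\beta'=\db\beta-\sum_j\db w_j\wedge\eta_j,\\
D(Dw_j)=\eps\Theta w_j,\qquad D^*(Dw_j)=2\eta_j^*\beta'+\eps\tau w_j.
\end{gather*}
The operator $\db$ on $(1,0)$-forms and the operator $D+D^*$ on $1$-forms have injective symbol. So if the three bounds hold in $H^k$, they hold in $H^{k+1}$.
\end{proof}

In the situation of Lemma \ref{bounds} we set
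$$
R=\lim\beta'/\mu,\qquad W_j=\lim Dw_j/\mu,\qquad\Xi=\lim D\beta/\mu=dR+\sum_jW_j\wedge\eta_j.
$$
Since $\eps/\mu\to0$, the forms $W_j$ are closed, and so is $\Xi$. Lemma \ref{hodge} provides flat sections $a_{jl},b_{jl}$ such that
\begin{equation}\label{classes}
W_j\equiv\sum_l(a_{jl}\eta_l+b_{jl}\bar\eta_l),\qquad
\Xi\equiv\sum_{j,l}(a_{jl}\,\eta_l\wedge\eta_j+b_{jl}\,\bar\eta_l\wedge\eta_j),
\end{equation}
where $\equiv$ means equality up to an $L^2$ limit of exact forms.

The next statement is the place where functions of quadratic growth are needed.

\begin{proposition}\label{key}
In the situation of Lemma \ref{bounds}, suppose that $\db\beta=o(\mu)$. Then $\lim Q(\beta)/\mu=0$.
\end{proposition}

\begin{proof}
By hypothesis $\Xi$ has type $(2,0)$. The form $\Xi-\sum a_{jl}\,\eta_l\wedge\eta_j$ is closed and of type $(2,0)$, hence harmonic. It is therefore orthogonal to the exact forms, and it is also orthogonal to the $(1,1)$-forms. By \eqref{classes} it is orthogonal to itself, so
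$$
\Xi=\sum_{j,l}a_{jl}\,\eta_l\wedge\eta_j.
$$
We trivialise $\sH$ on $\tilde X$ and choose vector valued functions $F_j$ with
$$
dF_j=W_j-\sum_la_{jl}\eta_l.
$$
They have at most linear growth. The $(1,0)$-form $R+\sum F_j\eta_j$ on $\tilde X$ is closed, and it has at most linear growth. Its primitive is thus a holomorphic map of at most quadratic growth, hence a polynomial in $z$. So there are polynomials $P_j$ such that
$$
R=\sum_j\sigma_j\eta_j,\qquad\sigma_j=P_j(z)-F_j.
$$
The form $R$ is $G$-equivariant, and the $\eta_j$ are independent on a dense set. Hence the $\sigma_j$ are equivariant, that is, they are smooth sections of $\sH$ on $X$. They satisfy $\db\sigma_j=-W_j^{0,1}$.

Dividing \eqref{EL} by $\mu$ and passing to the limit, we find $\db^*W_j^{0,1}=\eta_j^*R$. Taking $L^2$ inner products on $X$, we get
$$
\|R\|^2=\sum_j(\eta_j^*R,\sigma_j)=\sum_j(W_j^{0,1},\db\sigma_j)=-\sum_j\|W_j^{0,1}\|^2.
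$$
Therefore $\lim Q(\beta)^2/\mu^2=\|R\|^2+\sum\|W_j^{0,1}\|^2=0$.
\end{proof}

\begin{corollary}\label{approx}
Let $\delta>0$. If $\eps>0$ is small enough, every holomorphic $1$-form $\beta$ with values in an $\eps$-bundle satisfies $Q(\beta)\le\delta\sqrt\eps\,\|\beta\|$.
\end{corollary}

\begin{proof}
Otherwise there is a sequence with $\eps\to0$, $\|\beta\|=1$ and $Q(\beta)>\delta\sqrt\eps$. This contradicts Proposition \ref{key}, applied with $\mu=Q(\beta)$.
\end{proof}

\section{Vanishing via the cup product}\label{secvan}

The curvature of an $\eps$-bundle is zero along the Albanese fibres, so the following estimate is not a consequence of \eqref{BK} alone.

\begin{theorem}\label{gap}
There is $c>0$ such that, for all small $\eps>0$ and all $\eps$-bundles, one has $\Box''\ge c\eps$ on $(0,1)$-forms.
\end{theorem}

\begin{proof}
We argue by contradiction. Then there are $\eps_\nu$-bundles with $0<\eps_\nu\to0$, and $(0,1)$-forms of norm one in the spectral subspace of $\Box''$ for $[0,\eps_\nu/\nu]$. Their conjugates $\beta$ are $(1,0)$-forms with values in $(-\eps)$-bundles, and they lie in the corresponding spectral subspace of $\Box'$.

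\emph{Step 1. The limit exists at the scale $\sqrt\eps$.}
The operators $D'$ and $D'^*$ commute with $\Box'$. So the elliptic estimates for the powers of $\Box'$ give
$$
\beta=O(1),\qquad\Box'\beta=o(\eps),\qquad D'\beta=o(\sqrt\eps),\qquad D'^*\beta=o(\sqrt\eps).
$$
By \eqref{BK} we have $\db^*\db\beta=O(\eps)$. Hence $\|\db\beta\|^2\le C\eps$, and the ellipticity of $\db+\db^*$ yields $\db\beta=O(\sqrt\eps)$.

The ratio $Q(\beta)/\sqrt\eps$ is bounded. Indeed, if it tended to infinity along a subsequence, Proposition \ref{key} with $\mu=Q(\beta)$ would give a contradiction.

We can thus apply Lemma \ref{bounds} with $\mu=\sqrt\eps$, and we use the notation \eqref{classes}. Since $\mu\to0$, the sections $v_j=\lim w_j$ are flat, and $\lim\beta=\sum v_j\eta_j$. As the $\eta_j$ are orthonormal,
\begin{equation}\label{one}
\sum_j|v_j|^2=1.
\end{equation}

\emph{Step 2. Linear relations.}
The form $\Xi$ has type $(1,1)$, because $D'\beta=o(\sqrt\eps)$. It is primitive, because $\Lambda\db\beta$ is a constant multiple of $D'^*\beta$. Let $h$ be a flat section of $\sH$. By \eqref{classes}, the scalar form $\langle\Xi,h\rangle$ is cohomologous to
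$$
\sum_{j,l}\left(\langle a_{jl},h\rangle\,\eta_l\wedge\eta_j+\langle b_{jl},h\rangle\,\bar\eta_l\wedge\eta_j\right).
$$
So this class has no $(2,0)$-component, and its product with $\omega^{n-1}$ is zero. This holds for every $h$, hence
\begin{equation}\label{linear}
a_{jl}=a_{lj},\qquad\sum_jb_{jj}=0.
\end{equation}

\emph{Step 3. A quadratic relation.}
Write $\{\alpha\otimes h,\alpha'\otimes h'\}=\langle h,h'\rangle\,\alpha\wedge\bar\alpha'$ for the sesquilinear pairing of bundle valued forms. Since $D^2=-\eps\Theta$,
$$
\{Dw_j,Dw_k\}+\eps\langle w_j,w_k\rangle\Theta=-d\{Dw_j,w_k\}.
$$
Divide by $\eps$, integrate against an arbitrary closed form, and pass to the limit. We find that the closed form $\{W_j,W_k\}+\langle v_j,v_k\rangle\Theta$ is cohomologous to zero.

The class of $\{W_j,W_k\}$ does not change when $W_j$ and $W_k$ are replaced by their representatives \eqref{classes}. The resulting form is the pull-back of a constant form on $\mathrm{Alb}(X)$. This constant form is zero, since pull-back is injective on cohomology. The coefficient of $\eta_l\wedge\bar\eta_m$ gives
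$$
\langle a_{jl},a_{km}\rangle-\langle b_{jm},b_{kl}\rangle+\langle v_j,v_k\rangle\,\delta_{lm}=0
$$
for all $j,k,l,m$. Take $l=k$ and $m=j$, and sum over $j$ and $k$:
$$
\sum_{j,k}\langle a_{jk},a_{kj}\rangle-\Big|\sum_jb_{jj}\Big|^2+\sum_j|v_j|^2=0.
$$
By \eqref{one} and \eqref{linear} the left hand side equals $\sum|a_{jk}|^2+1$, a contradiction.
\end{proof}

\begin{corollary}\label{division}
There are $\eps_0>0$ and $C$ such that every $\eps$-bundle with $0<\eps\le\eps_0$ has the following properties.
\begin{enumerate}
\item Let $\Pi$ be the orthogonal projection onto the holomorphic sections. Then $\|s-\Pi s\|\le(c\eps)^{-1/2}\|\db s\|$ for every $L^2$ section $s$ with $\db s\in L^2$.
\item Every holomorphic $1$-form $\beta$ can be written as $\sum f_j\eta_j$, with holomorphic sections $f_j$ such that $\|f_j\|\le C\|\beta\|$.
\end{enumerate}
\end{corollary}

\begin{proof}
The non-zero spectrum of $\Box''$ on sections is contained in its spectrum on $(0,1)$-forms. So (1) follows from Theorem \ref{gap}.

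For (2), let $w$ be the minimiser for $\beta$. By (1) and Corollary \ref{approx},
$$
\|\beta-\Pi w\cdot\eta\|\le\|\beta'\|+C(c\eps)^{-1/2}\|\db w\|\le\delta\,(\sqrt\eps+Cc^{-1/2})\,\|\beta\|.
$$
Choosing $\delta$ and then $\eps_0$ small, we make this at most $\|\beta\|/2$. Moreover $\|\Pi w\|\le C\|\beta\|$. The remainder $\beta-\Pi w\cdot\eta$ is again holomorphic, so we can iterate and sum the resulting geometric series.
\end{proof}

\section{The Albanese kernel}

\begin{proof}[Proof of Theorem \ref{relT}]
Let $\rho$ be a unitary representation of $G$ on a Hilbert space $\sK$, with almost invariant vectors. For an $N$-equivariant map, or form, $f$ on $\tilde X$ with values in $\sK$, set
$$
\|f\|_\eps^2=\int_{\tilde X/N}|f|^2e^{-\eps|z|^2}\,dV.
$$
The maps of finite norm are the $L^2$ sections of an $\eps$-bundle $\sE_\eps$ on $X$. Indeed, over a small open subset of $X$ the sheets of $\tilde X/N$ are indexed by $a\in\Gamma$. If $\zeta$ is a branch of $z$, the weight on the sheet $a$ is
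$$
e^{-\eps|\zeta+a|^2}=e^{-\eps|\zeta|^2}\,\big|e^{-\eps(\zeta\cdot\bar a+|a|^2/2)}\big|^2,
$$
and the last factor is absorbed by a holomorphic change of frame.

\emph{Step 1. For $0<\eps\le\eps_0$ the bundle $\sE_\eps$ has a non-zero holomorphic section.}
Choose $\chi\in C_c^\infty(\tilde X)$ with $\sum_g\chi(g^{-1}x)=1$. For a unit vector $h\in\sK$, the map
$$
s(x)=\sum_{g\in G}\chi(g^{-1}x)\,\rho(g)h
$$
is $G$-equivariant. If $h$ is sufficiently close to being invariant, then $|s|\ge1/2$ everywhere and $\sup|ds|$ is as small as we wish. The weight $e^{-\eps|z|^2}$ is integrable on $\tilde X/N$. So $s$ is an $L^2$ section of $\sE_\eps$, and $\|\db s\|_\eps/\|s\|_\eps$ is arbitrarily small. By Corollary \ref{division}(1) we get $\Pi s\ne0$.

\emph{Step 2. Every holomorphic section of $\sE_{\eps_0/2}$ is an entire function of $z$.}
Let $0<\eps<\eps'\le\eps_0$, and let $f$ be holomorphic with $\|f\|_\eps<\infty$. By \eqref{BK0} we have $\|D'f\|_\eps\le C\|f\|_\eps$. Moreover
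$$
df=D'f+\eps f\sum_j\bar z_j\eta_j,\qquad|z|^2e^{-(\eps'-\eps)|z|^2}\le(\eps'-\eps)^{-1}.
$$
Hence $\|df\|_{\eps'}\le C(\eps'-\eps)^{-1/2}\|f\|_\eps$. By Corollary \ref{division}(2) we can write $df=\sum(\partial_jf)\,\eta_j$, where the $\partial_jf$ are holomorphic on all of $\tilde X$ and
$$
\|\partial_jf\|_{\eps'}\le C(\eps'-\eps)^{-1/2}\|f\|_\eps.
$$
Now let $\|f\|_{\eps_0/2}<\infty$, and let $\alpha$ be a multi-index of length $k\geq 1$. Dividing $[\eps_0/2,\eps_0]$ into $k$ equal intervals, we obtain
$$
\|\partial^\alpha f\|_{\eps_0}\le C^kk^{k/2}\,\|f\|_{\eps_0/2}.
$$
Choose a point $x_0$ where $z$ is a submersion. Near $x_0$ we have $f=F\circ z$ for a holomorphic germ $F$, and $\partial^\alpha f=(\partial^\alpha F)\circ z$. The mean value inequality gives $|\partial^\alpha F(z(x_0))|\le C^{k+1}k^{k/2}$. So the Taylor series of $F$ converges on all of $\C^q$. By the identity theorem, $f=F\circ z$ on $\tilde X$.

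\emph{Step 3. Conclusion.}
Take $f\ne0$ as in Step 2, which is possible by Step 1. For $g\in N$ we have $\rho(g)f(x)=f(gx)=f(x)$. So the values of $f$ are $N$-invariant vectors.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corhaag}]
By definition, a group with the Haagerup property has a unitary representation with almost invariant vectors whose coefficients vanish at infinity. For an amenable group one can take the regular representation. In such a representation no infinite subgroup fixes a non-zero vector. So if (P) holds, Theorem \ref{relT} shows that $N$ is finite.
\end{proof}

It remains to check the hypotheses of Theorem \ref{relT} under condition (3). This takes two lemmata. The first is Siegel's counting argument.

\begin{lemma}\label{surj}
Suppose that $\ord_of\le Cd$ for all $d\ge1$ and all non-zero $f\in\sO_d(\tilde X)$. Then the spaces $\sO_d(\tilde X)$ have finite dimension, and the Albanese map of $X$ is surjective.
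\end{lemma}

\begin{proof}
The first assertion holds because $\sO_d(\tilde X)$ injects into a space of jets at $o$.

Suppose that the analytic set $Z=z(\tilde X)\subset\C^q$ has dimension $m<q$; note that $m\ge1$. The set $Z$ contains a translate of $\Gamma$, so no non-zero polynomial vanishes on it. The polynomials of degree at most $d$ form a space of dimension at least $d^q/q!$, whereas $\dim\sO_{Z,z(o)}/\mathfrak m^k=O(k^m)$. So for some $c'>0$ and all large $d$, there is a non-zero polynomial $P$ of degree at most $d$ with $\ord_o(P\circ z)\ge c'd^{q/m}$. Since $0\ne P\circ z\in\sO_d(\tilde X)$, this is a contradiction.
\end{proof}

\begin{lemma}\label{poly}
Suppose that $\sO_2(\tilde X)$ has finite dimension and that $N$ acts trivially on it. Then {\rm(P)} holds.
\end{lemma}

\begin{proof}
For the norm $\sup|f|/(1+r)^2$, the positive and negative powers of any $g\in G$ act on $\sO_2(\tilde X)$ with at most quadratically growing operator norm. So all eigenvalues have modulus one. A common eigenfunction of the abelian group $\Gamma=G/N$ thus has $G$-invariant modulus, and it is constant by the maximum principle. Hence $\Gamma$ acts unipotently.

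Write $\delta_gf=f\circ g-f$. It suffices to show that an $N$-invariant holomorphic function $f$ which is killed by all $(k+1)$-fold products of the $\delta_g$ is a polynomial in $z$. We use induction on $k$, the case $k=0$ being clear.

The function $T(g_1,\dots,g_k)=\delta_{g_1}\cdots\delta_{g_k}f$ is invariant, hence constant. It is symmetric and multi-additive on $\Gamma$, so it extends to an $\R$-multilinear form on $\C^q$. The differential of $\delta_{g_2}\cdots\delta_{g_k}f$ descends to $X$, so this function is affine in $z$. Thus $T$ is $\C$-linear in its first variable, and by symmetry in all of them. The induction hypothesis now applies to $f-T(z,\dots,z)/k!$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{easy} we only have to show that (3) implies (4). Condition (3) passes to finite \'etale covers. By Lemma \ref{surj}, all these covers have surjective Albanese map, and $\sO_2(\tilde X)$ has finite dimension.

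Let $H$ be the image of $G$ in $\mathrm{GL}(\sO_2(\tilde X))$. It is finitely generated and amenable, hence almost solvable by the Tits alternative \cite{Tit72}. By a theorem of Delzant \cite{Del10}, a solvable quotient of a K\"ahler group is almost nilpotent, unless a subgroup of finite index of the K\"ahler group maps onto the fundamental group of a curve of genus at least two. Amenability excludes the latter case. So, after a finite \'etale cover, we can suppose that $H$ is torsion-free and nilpotent.

We now argue as in \cite{Cam95}. Since the Albanese map is surjective, the cup product $\bigwedge^2H^1(X,\Q)\to H^2(X,\Q)$ is injective. By Stallings' exact sequence \cite{Sta65}, the group $[G,G]/[G,[G,G]]$ is finite. Hence the commutator subgroup of any nilpotent quotient of $G$ is finite. So $H$ is free abelian, and $N$ acts trivially on $\sO_2(\tilde X)$.

By Lemma \ref{poly} hypothesis (P) holds, and Corollary \ref{corhaag} shows that $N$ is finite. An extension of a lattice by a finite normal subgroup has a free abelian subgroup of finite index. The corresponding cover of $X$ satisfies (4).
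\end{proof}

\begin{proof}[Proof of Corollary \ref{corlarge}]
Let $X'\to X$ be a cover as in (4). The Albanese map of $X'$ is surjective and induces an isomorphism on fundamental groups. So the fundamental group of any subvariety of a fibre has trivial image in $\pi_1(X')$. If $\pi_1(X)$ is generically large (resp.\ large), it follows that the general fibre (resp.\ every fibre) is finite.
\end{proof}

\end{document}
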